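\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{conv}[theo]{Convention}
\numberwithin{equation}{section}

\begin{document}

\title[Small scale equidistribution in the level aspect]{Non-concentration and small scale equidistribution of newforms in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
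Let $f$ be a holomorphic or Maass newform of squarefree level $N$, with bounded weight and eigenvalue. We prove that for every $\eta>0$, a subset of $Y_0(N)$ of relative measure $N^{-\eta}$ carries a proportion $O(N^{-c(\eta)})$ of the mass of $f$. Consequently the mass equidistributes in almost every ball of volume $N^{\delta}$, for any $\delta>0$, and the $L^1$ and $L^2$ norms of $f$ agree up to $N^{o(1)}$. The results are unconditional and hold for each individual form.

For Eisenstein series of prime level we find the mass of almost every such ball. Its density depends on the radius, because of the cusps. We also show that Hecke eigenfunctions on supersingular elliptic curves cannot concentrate on $N^{1-\eta}$ curves.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Foreword}
Let $f$ be a newform on $Y_0(N)=\Gamma_0(N)\backslash\mathbb H$ whose weight and eigenvalue stay bounded as $N$ grows. Kowalski, Michel and VanderKam \cite{KMV} proposed a level aspect version of the quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS}: the push-forward of $|f|^2d\mu$ to $Y_0(1)$ should become uniform. This is a theorem for holomorphic forms \cite{N,NPS}, and Pan and Young \cite{PY} established it for Eisenstein series.

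The push-forward is an average over about $N$ sheets, so QUE says little about where on $Y_0(N)$ the mass lies. The random wave model predicts that it is evenly spread at all scales beyond the wavelength, which here has order $1$. Pan and Young studied this question with test functions on $Y_0(M)$, for $M\mid N$. Their error term is acceptable when $M\le N^{1/10-\delta}$, which corresponds to subsets of $Y_0(N)$ of volume more than $N^{9/10}$.

The usual route to much smaller sets goes through the $L^4$ norm, and hence through moments of triple product $L$-functions. In the eigenvalue aspect, Humphries \cite{Hu} proved equidistribution in almost every ball nearly down to the wavelength, unconditionally for Eisenstein series and on the Lindel\"of hypothesis for cusp forms. For $L^4$ norms of cusp forms in the eigenvalue and depth aspects, see Ki \cite{Ki} and Fischer \cite{F}.

At prime level the expected bound $\|f\|_4\ll N^{\eps}\|f\|_2$, with respect to the probability measure, is out of reach of current moment estimates. For Maass forms one has $\|f\|_4^4\ll N^{\beta+\eps}\|f\|_2^4$ with $\beta=1/2$ \cite{LMY,KNS}. Buttcane and Khan \cite{BK} obtained a smaller positive $\beta$ for holomorphic forms of large weight. For Eisenstein series, Pan \cite{Pa} reduced the problem to a moment of $L$-functions. A bound with exponent $\beta$ excludes concentration on sets of relative measure $N^{-\eta}$ only for $\eta>\beta$. Arguments which use just the local tree structure, such as that of Brooks and Lindenstrauss \cite{BrL}, treat sets of size a small power of $N$.

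In this paper we exclude concentration for every $\eta>0$. We use neither period formulas nor subconvexity.

\subsection{First results}
\begin{conv}\label{conv}
The following notation is in force throughout.
\begin{itemize}
\item $N$ is squarefree, $d\mu=y^{-2}dx\,dy$, and $m=\mu/\Vol(Y_0(N))$. Norms and inner products are taken with respect to the probability measure $m$.
\item We fix $\Lambda\ge1$. An \emph{eigenform} of level $N$ is a Maass form for $\Gamma_0(N)$, with any character $\chi$, whose weight and Laplace eigenvalue are at most $\Lambda$ in absolute value, and which is an eigenfunction of $T_n$ for $(n,N)=1$. It need not be cuspidal. Holomorphic forms of weight $\kappa$ are included, after multiplication by $y^{\kappa/2}$.
\item A \emph{cuspidal newform} is an eigenform which is a holomorphic newform or a Maass newform of weight $0$ or $1$. We normalize it by $\|f\|_2=1$.
\item $\cM_Rg(z)$ is the mean value of $g$ over the ball of radius $R$ about $z$ in $\mathbb H$. For $R\ge1$ this ball has volume $\asymp e^R$.
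\item Implied constants may depend on $\Lambda,\eps,\eta,\delta,T$. The letter $c$ denotes a positive constant depending only on $\eta$ or $\delta$, not always the same.
\end{itemize}
\end{conv}

\begin{theo}\label{cusp}
Let $0<\eta<1$, and let $f$ be a cuspidal newform of squarefree level $N$. For every measurable $S\subset Y_0(N)$ with $m(S)\le N^{-\eta}$, we have
\[
\int_S|f|^2\,dm\ll N^{-c}.
\]
\end{theo}

This determines the typical size of $f$ up to a factor $N^{o(1)}$.

\begin{coro}\label{size}
For every $\eps>0$ we have $m\{|f|\ge\frac12\}\gg N^{-\eps}$, and hence $\|f\|_1\gg N^{-\eps}$. If $f$ is holomorphic, then $m\{N^{-\eps}\le|f|\le N^{\eps}\}\to1$ as $N\to\infty$.
\end{coro}

\subsection{Shrinking sets in the level aspect}
\begin{theo}\label{balls}
Let $0<\delta<1$ and $R\ge\delta\log N$, and let $f$ be a cuspidal newform of squarefree level $N$. Then
\[
\cM_R|f|^2(z)=1+O(N^{-c})
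\]
for all $z$ outside a set of $m$-measure $O(N^{-c})$.
\end{theo}

Thus equidistribution holds in almost every ball whose volume is an arbitrarily small power of $N$. For Eisenstein series the answer is different.

\begin{theo}\label{eis}
Fix $T\in\mathbb R$ and $0<\delta<1$. Let $N$ be prime, let $\chi$ be an even primitive character modulo $N$, and let $E=E_\infty(z,\frac12+iT,\chi)$. If $\delta\log N\le R\le\delta^{-1}\log N$, then
\begin{equation}\label{eismain}
\Vol(Y_0(N))\,\cM_R|E|^2(z)=\log N+2R+4\Re\frac{L'}{L}(1+2iT,\overline\chi)+O\big((\log\log N)^2\big)
\end{equation}
for all $z$ outside a set of $m$-measure $O(1/\log\log N)$. The main term is at least $R$ for large $N$.
\end{theo}

All of these statements come from one theorem. Define the \emph{height} and the truncated surface by
\[
\hgt(z)=\hgt_N(z)=\max_{d\mid N}\ \max_{\gamma\in SL_2(\mathbb Z)}\Im\,\gamma(dz),\qquad Y(H)=\{z\in Y_0(N):\hgt(z)\le H\}.
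\]

\begin{theo}\label{main}
Let $0<\eta<1$, and let $f$ be any eigenform of squarefree level $N$. Suppose that $1\le H\le N$, and that $S\subset Y(H)$ is measurable with $m(S)\le N^{-\eta}H^{-1}$. Then
\[
\int_S|f|^2\,dm\ll N^{-c}\int_{Y(N^2)}|f|^2\,dm.
\]
\end{theo}

The proof also applies to definite quaternion algebras.

\begin{theo}\label{super}
Let $0<\eta<1$ and let $N$ be prime. Let $\phi$ be a function on the supersingular $j$-invariants in characteristic $N$ which is an eigenfunction of $T_n$ for all $(n,N)=1$. For every set $S$ of at most $N^{1-\eta}$ such invariants,
\[
\sum_{j\in S}|\phi(j)|^2\ll N^{-c}\sum_j|\phi(j)|^2.
\]
In particular, if $\phi\ne0$, then $\phi$ has $\gg N^{1-\eps}$ nonzero values.
\end{theo}

For comparison, the sup-norm bound of \cite{KNS} gives this for $\eta>1/2$.

\subsection{Main term discussion}
For primitive $\chi$, the shrinking set formula of \cite[\S1.3]{PY} has the main term $\log(N^2/M)+4\Re\frac{L'}{L}(1+2iT,\overline\chi)$, together with an irregular term which reflects the cusps. Formally setting $M=N$ gives $\log N+4\Re\frac{L'}L$. Theorem \ref{eis} shows that this is indeed the background density of $|E|^2$, although $M=N$ is far outside the range of that formula.

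The extra $2R$ comes from the constant terms. Each of the two cusps holds one unit of mass per unit of $\log\hgt$, and a typical ball of radius $R$ samples the heights up to $e^R$ and no others. These regions also explain the factor $H^{-1}$ in Theorem \ref{main}: the set where $\hgt\asymp H$ has measure about $H^{-1}$, and $E$ does concentrate there.

\subsection{Limitations}
Our exponent $c$ is very small, and we do not prove the $L^4$ conjecture. We treat almost all balls, whereas \cite{PY} treats every fiber over $Y_0(M)$, so neither result contains the other. Some exceptional set is needed in Theorem \ref{balls}, since cusp forms decay in the cusps. Siegel's theorem makes the implied constants ineffective for dihedral forms, and for $E$ when $T=0$ and $\chi$ is real.

We assume that $N$ is squarefree and $\Lambda$ is fixed because otherwise the spectrum can contain polynomially many Eisenstein series or dihedral forms for which $\lambda(p^2)$ has a positive mean.

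\subsection{Strategy of the proof}
Suppose that $f$ concentrates on a small set $S$. As in the work of Iwaniec and Sarnak \cite{IS} and of Bourgain and Lindenstrauss \cite{BL}, the Hecke relations force $S$ to return to itself often under $T_p$ or $T_{p^2}$. The number of returns is as large as the Ramanujan bound allows, but no larger. So the spectral gap gives no contradiction. Nor should it, since a neighborhood of a cusp returns to itself just as often.

We show that $S$ has to imitate a cusp. Take $p$ of size $P$, a small power of $N$. By an argument of Linnik type, as in Duke and Kowalski \cite{DK}, only a few Maass forms have eigenvalues biased enough to account for the returns. For each further prime $\ell\asymp P$, the $\ell$-neighbors of $S$ inherit the returns, and these must be accounted for by the same few forms. Hence these sets of neighbors overlap heavily as $\ell$ varies.

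The Cauchy--Schwarz inequality then produces primes $\ell\ne\ell'$ for which
\[
\{z\in Y_0(N\ell\ell'):\ \ell z\in S,\ \ell'z\in S\}
\]
is smaller than $S$ by a factor $P$, and still returns to itself often. A biased form accounts for this as well. Since such forms are rare even when the level varies, we can arrange that it is old at $\ell$ and $\ell'$.

We have then found a cusp form of level $N$ which concentrates on a set $P$ times smaller than $S$. In a true cusp this step would amount to climbing higher. Away from the cusps it cannot be repeated indefinitely.

\subsection{Structure of the paper}
Section \ref{sec2} introduces the averaging operator, and Section \ref{sec3} studies its spectrum. The descent just described is carried out in Section \ref{sec4}, where Theorem \ref{main} is proved. Sections \ref{sec5}, \ref{sec6} and \ref{sec7} deal with cusp forms, Eisenstein series and supersingular curves.

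\section{Heights and Hecke operators}\label{sec2}

\subsection{Heights}
Two facts are immediate from the definition. Moving a point through a distance $r$ multiplies its height by at most $e^r$. Replacing $z$ by $(az+b)/d$, with $a,b,d\in\mathbb Z$ and $ad=n>0$, multiplies its height by at most $n$.

If $W$ is an Atkin--Lehner matrix of determinant $d\mid N$ with bottom row $(Nc_1,dc_2)$, then
\begin{equation}\label{AL}
N\,\Im Wz=\frac{(N/d)\,y}{|c_1(N/d)z+c_2|^2}.
\end{equation}
As $N$ is squarefree, it follows that $\hgt(z)=N\max_W\Im Wz$. Therefore
\begin{equation}\label{zones}
\{\hgt>H\}=\bigcup_{d\mid N}W_d\,\{0\le x<1,\ y>H/N\}.
\end{equation}
For $H\ge1$, each of these strips embeds in $Y_0(N)$.

\subsection{Adelic notation}
Let $G=PGL_2$, $K_\ell=G(\mathbb Z_\ell)$, and $X=G(\mathbb Q)\backslash G(\mathbb A)$. We view functions on $Y_0(N')$, for any $N'$, as functions on $X$ which are right invariant under $PSO_2(\mathbb R)K_0(N')$. Then $m$ is the invariant probability measure on $X$, and inner products do not depend on the level.

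Let $t_\ell=\operatorname{diag}(1,\ell)\in G(\mathbb Q_\ell)$. If $g$ has level prime to $\ell$, then $g(xt_\ell)$ corresponds to $g(\ell z)$. The average of $g$ over the $\ell+1$ Hecke neighbors of $x$ is
\[
A_\ell g(x)=\int_{K_\ell}g(xkt_\ell)\,dk=\frac{\sqrt\ell}{\ell+1}T_\ell g(x).
\]
Here $dk$ has total mass $1$, and $T_ng(z)=n^{-1/2}\sum_{ad=n}\sum_{b\,(d)}g(\frac{az+b}{d})$.

\subsection{The averaging operator}
From now until the end of Section \ref{sec4}, we fix $\eta$ and take $N$ large. Put
\[
P=N^{\eta/100},\qquad \cP=\{p\in(P,2P]:p\nmid N\},\qquad \cL=\{\ell\in(2P,4P]:\ell\nmid N\},
\]
where $p$ and $\ell$ are primes. Both sets have $\asymp P/\log P$ elements.

Fix a smooth nonnegative point-pair invariant of total mass $1$, which vanishes at distance greater than $1$ and is positive at distance at most $1/2$. Let $\cK$ be the associated integral operator, and let $h(t)$ be its Selberg transform. In the strip $|\Im t|\le\frac12$, the function $h$ decays rapidly and $|h|\le1$. Define
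\[
\cB=\cK\circ\frac1{|\cP|}\sum_{p\in\cP}(T_p+T_{p^2}).
\]
This operator is self-adjoint and preserves positivity. It has the form
\[
\cB g(x)=\int g(xb)\,d\nu(b),
\]
where $\nu$ is a positive measure on $G(\mathbb R)\times\prod_{p\in\cP}G(\mathbb Q_p)$ of total mass at most $3P$. For $b$ in the support of $\nu$ we have $\hgt(xb)\le11P^2\hgt(x)$. Also, $b$ commutes with $G(\mathbb Q_\ell)$ for every $\ell\in\cL$.

\begin{lemma}\label{sub}
If $f$ is an eigenform of level $N$, then $|f|\ll\cK|f|$ and $|f|\ll\cB|f|$ pointwise.
\end{lemma}
\begin{proof}
The first bound is the interior estimate for solutions of an elliptic equation. It is uniform in $z$, because the Laplacian of weight $\kappa$ commutes with the affine maps of $\mathbb H$.

The triangle inequality gives $|\lambda_f(n)||f|\le T_n|f|$ for $(n,N)=1$. The relation $\lambda_f(p)^2-\lambda_f(p^2)=\chi(p)$ gives $|\lambda_f(p)|+|\lambda_f(p^2)|\ge1$. Thus $|f|\le(T_p+T_{p^2})|f|$. Now average over $p$ and apply $\cK$.
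\end{proof}

The number of $\gamma\in SL_2(\mathbb Z)$ which move $z$ by at most $2$ is $O(\hgt(z))$. Hence, for $g\ge0$ of level $N$,
\begin{equation}\label{kernel}
\cK g(z)\ll N^{1+\eps}H\int_{Y(3H)}g\,dm\qquad(z\in Y(H)).
\end{equation}

\section{Spectral decomposition}\label{sec3}

\subsection{Classical theory}
Let $\mathcal F$ be the set of Hecke--Maass newforms $v$ of weight zero and trivial character, whose level $N_v\le N^2$ is squarefree and has no prime factor in $\cP$. The spectral parameter $t_v$ is not restricted. We normalize by $\|v\|_2=1$, and write $v_d(z)=v(dz)$. We need three known bounds:
\begin{gather}
|\lambda_v(p)|\le p^\theta+p^{-\theta},\qquad\theta=7/64,\label{KS}\\
\sum_{n\le x}|\lambda_v(n)|^2\ll x\big(xN_v(1+|t_v|)\big)^\eps\qquad(x\ge1),\label{Iw}\\
\|v\|_\infty\ll N_v(1+|t_v|).\label{sup}
\end{gather}
The first is due to Kim and Sarnak \cite{KS}. The second is due to Iwaniec \cite{I1}, and holds for all cuspidal newforms (see \cite[\S2]{HM}). The third is a weak form of the main theorem of \cite{Te}.

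Let $n$ be either $1$ or a product of two distinct primes in $\cL$. The cuspidal subspace of $L^2(Y_0(Nn))$ is the orthogonal sum of the spaces $\operatorname{span}\{v_d:dN_v\mid Nn\}$, over $v\in\mathcal F$ with $N_v\mid Nn$. On such a space $\cB$ acts by the scalar
\[
\beta_v=\frac{h(t_v)}{|\cP|}\sum_{p\in\cP}\big(\lambda_v(p)+\lambda_v(p^2)\big).
\]
Since $\lambda_v(p^2)=\lambda_v(p)^2-1$, the bound \eqref{Iw} gives
\begin{equation}\label{beta}
\beta_v\ll|h(t_v)|\big(N(1+|t_v|)\big)^\eps\ll N^\eps.
\end{equation}

The Gram matrix of the $v_d$ is the tensor product over $p\mid Nn/N_v$ of the matrices $\big(\begin{smallmatrix}1&r_p\\r_p&1\end{smallmatrix}\big)$, where $r_p=\lambda_v(p)\sqrt p/(p+1)$. By \eqref{KS} we have $|r_p|\le0.95$, so the least eigenvalue is $\gg N^{-\eps}$. The projection $\Pi_v$ onto the span of the $v_d$ therefore satisfies
\begin{equation}\label{gram}
\|\Pi_vg\|_2^2\ll N^\eps\sum_{dN_v\mid Nn}|\langle g,v_d\rangle|^2.
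\end{equation}

\subsection{Forms with biased eigenvalues}
Let $\mathfrak F_j(Q)$ be the set of cuspidal representations of $GL_j/\mathbb Q$ of analytic conductor at most $Q$, with unitary central character trivial on $\mathbb R_{>0}$. Let $q_\pi$ be the conductor of $\pi$. Thorner and Zaman \cite[Theorem 1.1]{TZ} proved that
\begin{equation}\label{LS}
\sum_{\pi\in\mathfrak F_j(Q)}\Big|\sum_{\substack{n\le x\\(n,q_\pi)=1}}b_n\lambda_\pi(n)\Big|^2\ll_j(xQ)^\eps\big(x+Q^{j^2+j}|\mathfrak F_j(Q)|\big)\sum_{n\le x}|b_n|^2.
\end{equation}
Moreover $|\mathfrak F_j(Q)|\ll_jQ^{2j+\eps}$, as recalled in \cite[\S1]{TZ}.

For fixed $\tau>0$, put $\cX(\tau)=\{v\in\mathcal F:|\beta_v|\ge N^{-\tau}\}$.

\begin{lemma}\label{few}
There is $C_0=C_0(\eta)$ with the following property. If $N^\tau\le P^{1/5}$, then every $v\in\cX(\tau)$ has $|t_v|\le N$, and $|\cX(\tau)|\ll_\tau N^{C_0\tau}$.
\end{lemma}
\begin{proof}
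The first claim follows from \eqref{beta} and the decay of $h$.

A nontrivial quadratic character is ramified at some prime, and twisting $v\in\mathcal F$ by it makes the conductor divisible by the square of that prime. So no $v\in\mathcal F$ is dihedral, and no two are quadratic twists of each other. Hence $\Sym^2v$ is cuspidal on $GL_3$ \cite{GJ}, and it determines $v$ \cite[Theorem 4.1.2]{R}.

If $v\in\cX(\tau)$, then one of $\pi=v$ and $\pi=\Sym^2v$ satisfies
\begin{equation}\label{s1}
|s_1|\ge\tfrac12N^{-\tau}|\cP|\ge P^{3/4},\qquad\text{where }s_i=\sum_{p\in\cP}\lambda_\pi(p)^i.
\end{equation}
The analytic conductor of $\pi$ is at most $Q=N^7$. Fix $r=r(\eta)$ with $P^r\ge Q^{19}$, and let $b_n$ be the indicator function of the products of $r$ distinct primes from $\cP$. Then $\sum b_n\lambda_\pi(n)$ is the $r$-th elementary symmetric function of the numbers $\lambda_\pi(p)$.

For $2\le i\le r$, the bound \eqref{KS} gives $s_i\ll P^{1+2i\theta}\le P^{23i/32}$, which is $o(|s_1|^i)$. By Newton's identities, $|\sum b_n\lambda_\pi(n)|\gg|s_1|^r$. Now \eqref{LS}, with $x=(2P)^r$, shows that the number of $\pi$ satisfying \eqref{s1} is
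\[
\ll N^\eps P^r|\cP|^r(N^{-\tau}|\cP|)^{-2r}\ll N^{2r\tau+2\eps}.
\]
Taking $\eps=\tau$ finishes the proof.
\end{proof}

\subsection{Thin functions}
We call $g\in L^2(Y_0(Nn))$ \emph{thin} if it vanishes outside a set $U$ with
\[
m(U)\,\sup_U\hgt_{Nn}\le P^{-10}.
\]

\begin{lemma}\label{thin}
Let $g$ be thin, and let $N^\tau\le P^{1/5}$. Then
\begin{gather}
\|\cB g\|_2\ll N^\eps\|g\|_2,\label{ta}\\
\|\cB g\|_2^2\ll N^{-2\tau}\|g\|_2^2+N^\eps\sum_{v\in\cX(\tau)}\ \sum_{dN_v\mid Nn}|\langle g,v_d\rangle|^2.\label{tb}
\end{gather}
If $n=1$, then also
\begin{equation}\label{tc}
\frac1{|\cL|}\sum_{\ell\in\cL}\|A_\ell\cK g\|_2^2\ll N^\eps P^{-1}\|g\|_2^2.
\end{equation}
\end{lemma}
\begin{proof}
Put $N'=Nn$. The cusps of $Y_0(N')$ are the points $1/u$ with $u\mid N'$. By \cite[Theorem 6.1]{Y}, the Eisenstein series of trivial character are
\[
E_{1/u}(z,s)=N'^{-s}\prod_{p\mid N'}(1-p^{-2s})^{-1}\sum_{a\mid u}\ \sum_{b\mid N'/u}\frac{\mu(a)\mu(b)}{(ab)^s}E\Big(\frac{bu}az,s\Big).
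\]
Here $E(z,s)$ has level one, and $E(z,\frac12+it)\ll(1+|t|)^3\hgt_1(z)^{1/2}$. Thus
\[
E_{1/u}(z,\tfrac12+it)\ll N'^{-1/2+\eps}(1+|t|)^3\hgt_{N'}(z)^{1/2}.
\]
Let $g_0$ be the sum of the constant and continuous parts of $g$. Parseval's formula, with $\Vol(Y_0(N'))=N'^{1+o(1)}$, gives
\[
\|\cK g_0\|_2^2\ll N^\eps\Big(\int|g|\,\hgt_{N'}^{1/2}\,dm\Big)^2\le N^\eps P^{-10}\|g\|_2^2.
\]
Since $\|\cB g_0\|_2\le3P\|\cK g_0\|_2$ and $\|A_\ell\|\le1$, the contribution of $g_0$ is acceptable in all three estimates.

For the cuspidal part, \eqref{ta} follows from \eqref{beta}, and \eqref{tb} follows from \eqref{gram}. Finally, \eqref{tc} holds because the average of $|h(t_v)\lambda_v(\ell)|^2/\ell$ over $\cL$ is $O(N^\eps P^{-1})$, by \eqref{Iw}.
\end{proof}

\section{The descent}\label{sec4}

\subsection{Peaks}
Let $\sigma>0$ and $V,H\ge1$. A \emph{$(\sigma,V,H)$-peak} is a continuous function $F\ge0$ on $Y_0(N)$ such that
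\begin{gather}
F\le N^\sigma\cK F,\qquad F\le N^\sigma\cB F,\label{p1}\\
\int_{Y(NH)}F^2\,dm\le1,\qquad\int_{Y(H)\cap\{F\ge V\}}F^2\,dm\ge N^{-\sigma}.\label{p2}
\end{gather}

\begin{prop}\label{descent}
There are $C\ge1$ and $\sigma_0>0$, depending only on $\eta$, such that the following holds for $0<\sigma\le\sigma_0$ and $N\ge N_0(\eta,\sigma)$. Suppose that there is a $(\sigma,V,H)$-peak with $H\le N^9$ and $V^2\ge P^{20}H$. Then there is a $(C\sigma,V^*,4PH)$-peak $F^*$ with
\[
(V^*)^2=N^{-C\sigma}PV^2\qquad\text{and}\qquad\sup F^*\le N^3.
\]
\end{prop}

\begin{conv}
In the proof, $A\lessapprox B$ means that $A\le N^{C'\sigma}B$ for all $N\ge N_0(\eta,\sigma)$, where $C'$ depends only on $\eta$. This notation absorbs constants, logarithms and factors $N^\eps$. It is used a bounded number of times, and we take $\sigma_0$ so small that every factor $N^{C'\sigma}$ which occurs is at most $P^{1/5}$.
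\end{conv}

The proof occupies the next four subsections. Let $F$ be the given peak.

\subsection{Two level sets}
Put $H_1=H$ and $H_2=11P^2H$, and let
\[
U_1=Y(H_1)\cap\{F\ge V\},\qquad U_2=Y(H_2)\cap\{F\ge V/P^2\}.
\]
For $x\in U_1$ we have $F(x)\le N^\sigma\int F(xb)\,d\nu(b)$. Those $b$ with $xb\notin U_2$ contribute at most $3N^\sigma V/P\le F(x)/2$. Multiplying by $F(x)$ and integrating over $U_1$, we get
\[
\langle F\one_{U_1},\cB(F\one_{U_2})\rangle\ge\tfrac12N^{-2\sigma}.
\]

Since $F^2\le N^{2\sigma}\cK(F^2)$, it follows from \eqref{kernel} and \eqref{p2} that $F\le N^6$ on $Y(H_2)$. We may therefore split the values of $F$ into $O(\log N)$ dyadic ranges. This gives $V_1\ge V$ and $V_2\ge V/P^2$ such that the indicator functions $a_i$ of the sets $Y(H_i)\cap\{F\ge V_i\}$ satisfy
\begin{equation}\label{I}
I:=\langle a_1,\cB a_2\rangle\ge\frac{N^{-3\sigma}}{V_1V_2},\qquad\int a_i\,dm\le\frac1{V_i^2}.
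\end{equation}

We have $V_i^2\ge P^{16}H$. So a function of level $N$ is thin whenever its support lies in $Y(4PH_2)$ and has measure $\lessapprox P/V_i^2$. This covers every function of level $N$ to which we apply Lemma \ref{thin} below.

Let $\tilde a_i$ equal $2N^\sigma F/V_i$ on the set $Y(3H_2)\cap\{F\ge V_i/(2N^\sigma)\}$, and let it vanish elsewhere. The first inequality in \eqref{p1} gives $a_i\le\cK\tilde a_i$. By \eqref{p2}, the function $\tilde a_i$ is thin and $\|\tilde a_i\|_2\le2N^\sigma/V_i$. Since $A_\ell$ preserves positivity, \eqref{tc} and Markov's inequality give a set $\cL_1\subset\cL$ with $|\cL_1|\ge\frac34|\cL|$ such that
\begin{equation}\label{Al}
\|A_\ell a_i\|_2^2\lessapprox\frac1{PV_i^2}\qquad(\ell\in\cL_1,\ i=1,2).
\end{equation}

\subsection{The neighbors overlap}
For $\ell\in\cL$, $x\in X$ and $b$ in the support of $\nu$, define
\[
\xi_\ell(x,b)=\int_{K_\ell}a_1(xkt_\ell)\,a_2(xbkt_\ell)\,dk.
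\]
We write $\iint$ for integration against $dm(x)\,d\nu(b)$. As $b$ commutes with $kt_\ell$ and $m$ is invariant,
\begin{equation}\label{xi}
\iint\xi_\ell=I.
\end{equation}
Since $0\le a_i\le1$, we also have
\begin{equation}\label{xi2}
\xi_\ell(x,b)^2\le A_\ell a_1(x)\,A_\ell a_2(xb).
\end{equation}

The next lemma says that all the $\xi_\ell$ essentially live on one small set.

\begin{lemma}\label{overlap}
There is a set $\mathcal Z$ of pairs $(x,b)$, independent of $\ell$, such that
\[
(m\times\nu)(\mathcal Z)\lessapprox\frac P{V_1V_2}\qquad\text{and}\qquad\iint_{\mathcal Z}\xi_\ell\ge\frac I2\quad\text{for all }\ell\in\cL.
\]
\end{lemma}
\begin{proof}
Put
\[
\mathcal W=\sum_{v\in\cX(5\sigma)}\ \sum_{dN_v\mid N}|v_d|^2,\qquad\Omega_i=Y(4PH_2)\cap\{\mathcal W\ge N^{-12\sigma}V_i^2/P\}.
\]
Lemma \ref{few} gives $\int\mathcal W\,dm\lessapprox1$, so that $m(\Omega_i)\lessapprox P/V_i^2$. Let
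\[
\mathcal Z=\{(x,b):x\in\Omega_1,\ xb\in\Omega_2\}.
\]
Its measure is $\langle\one_{\Omega_1},\cB\one_{\Omega_2}\rangle$, which is $\lessapprox P/(V_1V_2)$ by \eqref{ta}.

Now fix $\ell$, and let $g_i=(A_\ell a_i)^{1/2}$. Then $\|g_i\|_2\le1/V_i$. The nonzero values of $A_\ell a_i$ are at least $1/(\ell+1)$. Hence $g_i$ vanishes outside a subset of $Y(4PH_2)$ of measure at most $5P/V_i^2$.

Let $g_i'=g_i(1-\one_{\Omega_i})$. By the Cauchy--Schwarz inequality and the definition of $\Omega_i$,
\[
\sum_{v\in\cX(5\sigma)}\ \sum_{dN_v\mid N}|\langle g_i',v_d\rangle|^2\le\|g_i'\|_2^2\int_{\{g_i'\ne0\}}\mathcal W\,dm\le5N^{-12\sigma}\|g_i'\|_2^2.
\]
So \eqref{tb}, with $\tau=5\sigma$, gives $\|\cB g_i'\|_2\ll N^{-5\sigma}/V_i$. By \eqref{xi2}, the integral of $\xi_\ell$ over the complement of $\mathcal Z$ is at most
\[
\langle\cB g_1',g_2\rangle+\langle g_1,\cB g_2'\rangle\ll\frac{N^{-5\sigma}}{V_1V_2}.
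\]
By \eqref{I} this is less than $I/2$. Together with \eqref{xi}, this proves the lemma.
\end{proof}

\subsection{Raising the level}
For distinct $\ell,\ell'\in\cL$, put
\[
w_i(x)=a_i(xt_\ell)\,a_i(xt_{\ell'}),\qquad\text{that is,}\qquad w_i(z)=a_i(\ell z)\,a_i(\ell'z).
\]
These are indicator functions on $Y_0(N\ell\ell')$.

\begin{lemma}\label{raise}
There is $C_1=C_1(\eta)$ such that every $\cL_2\subset\cL_1$ with $|\cL_2|\ge\frac12|\cL|$ contains distinct primes $\ell,\ell'$ for which
\[
0<\|w_1\|_2^2\le\frac{N^{C_1\sigma}}{PV^2}\qquad\text{and}\qquad\|\cB w_1\|_2\ge N^{-C_1\sigma}\|w_1\|_2.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{overlap}, \eqref{I} and the Cauchy--Schwarz inequality,
\[
\iint\Big(\frac1{|\cL_2|}\sum_{\ell\in\cL_2}\xi_\ell\Big)^2\ge\frac{(I/2)^2}{(m\times\nu)(\mathcal Z)}\gtrapprox\frac1{PV_1V_2}.
\]
We expand the square. By \eqref{xi2}, \eqref{ta} and \eqref{Al},
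\[
\iint\xi_\ell^2\le\langle A_\ell a_1,\cB A_\ell a_2\rangle\lessapprox\frac1{PV_1V_2}.
\]
The diagonal terms thus contribute $\lessapprox1/(P^2V_1V_2)$, which is negligible. Hence there are distinct $\ell,\ell'\in\cL_2$ with
\[
\iint\xi_\ell\,\xi_{\ell'}\gtrapprox\frac1{PV_1V_2}.
\]

The functions $a_i$ are invariant under $K_\ell$ and $K_{\ell'}$. So for $k\in K_\ell$ and $k'\in K_{\ell'}$ we have $w_i(xkk')=a_i(xkt_\ell)\,a_i(xk't_{\ell'})$. Replacing $x$ by $xkk'$ and integrating over $k$ and $k'$, we obtain
\[
\langle w_1,\cB w_2\rangle=\iint\xi_\ell\,\xi_{\ell'},\qquad\|w_i\|_2^2=\int w_i\,dm=\langle A_\ell a_i,A_{\ell'}a_i\rangle.
\]
In particular $w_1\neq0$, and $\|w_i\|_2^2\lessapprox1/(PV_i^2)$ by \eqref{Al}. Therefore
\[
\|\cB w_1\|_2\ge\frac{\langle w_1,\cB w_2\rangle}{\|w_2\|_2}\gtrapprox\frac1{\sqrt P\,V_1}\gtrapprox\|w_1\|_2.
\]
Since $V_1\ge V$, and none of the exponents depends on $\cL_2$, the lemma follows.
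\end{proof}

\subsection{Lowering the level}
Put $\tau=(C_1+1)\sigma$. The level of a form in $\mathcal F$ has $O(1)$ prime factors in $\cL$, and $|\cX(\tau)|\lessapprox1$ by Lemma \ref{few}. Let $\cL_2$ consist of the primes in $\cL_1$ which divide the level of no form in $\cX(\tau)$. Then $|\cL_2|\ge\frac12|\cL|$. Choose $\ell,\ell'\in\cL_2$ as in Lemma \ref{raise}.

If $w_1(z)\ne0$, then $\ell z$ and $\ell'z$ lie in $Y(H)$. It follows that
\begin{equation}\label{htw}
\hgt_N(uz)\le4PH\qquad\text{for each }u\mid\ell\ell'.
\end{equation}
Thus $\hgt_{N\ell\ell'}(z)\le4PH$, and $w_1$ is thin. Comparing Lemma \ref{raise} with \eqref{tb}, we find $v\in\cX(\tau)$ and $d$ with $dN_v\mid N\ell\ell'$ such that
\[
|\langle w_1,v_d\rangle|^2\gtrapprox\|w_1\|_2^2.
\]
By the choice of $\cL_2$, we have $N_v\mid N$. As $w_1$ is an indicator function, the Cauchy--Schwarz inequality gives
\[
\int w_1|v_d|^2\,dm\ge2N^{-C_2\sigma}
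\]
for some $C_2=C_2(\eta)>0$.

Take $C=C_1+C_2+3$, and define $V^*$ as in the proposition. The points where $|v_d|<V^*$ contribute at most $(V^*)^2\|w_1\|_2^2\le N^{-C_2\sigma}$ to the last integral.

Write $d=d_0u$ with $d_0N_v\mid N$ and $u\mid\ell\ell'$. Put $F^*=|v_{d_0}|$, which is a function on $Y_0(N)$ with $\|F^*\|_2=1$. We have $|v_d(z)|=F^*(uz)$, and the map $z\mapsto uz$ from $Y_0(N\ell\ell')$ to $Y_0(N)$ preserves $m$. In view of \eqref{htw},
\[
\int_{Y(4PH)\cap\{F^*\ge V^*\}}(F^*)^2\,dm\ge N^{-C_2\sigma}.
\]
This proves \eqref{p2} for $F^*$, with the new parameters.

Next, $v_{d_0}$ is an eigenfunction of $\cB$ and of $\cK$, with eigenvalues $\beta_v$ and $h(t_v)$. We have $|\beta_v|\ge N^{-\tau}$ and $|t_v|\le N$, so $|h(t_v)|\ge N^{-\tau-\sigma}$ by \eqref{beta}. Taking absolute values in the eigenvalue equations gives \eqref{p1} for $F^*$, with $C\sigma$ in place of $\sigma$. Finally $\sup F^*\le N^3$ by \eqref{sup}. This completes the proof of Proposition \ref{descent}.\qed

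\subsection{Proof of Theorem \ref{main}}
Let $J=\lceil700/\eta\rceil$. Choose $\sigma>0$ such that
\[
C^J\sigma\le\min\{\sigma_0,\ \eta/(100J)\}.
\]
We may assume that $N$ is large and that $\int_{Y(N^2)}|f|^2dm=1$. We claim that $\int_S|f|^2dm\le2N^{-\sigma}$.

Suppose not, and put $V^2=P^{50}H$. The part of $S$ where $|f|<V$ contributes at most $V^2m(S)\le P^{-50}\le N^{-\sigma}$. Together with Lemma \ref{sub}, this shows that $|f|$ is a $(\sigma,V,H)$-peak.

Now apply Proposition \ref{descent} repeatedly. After $j\le J$ steps we have a $(C^j\sigma,V^{(j)},H^{(j)})$-peak with
\[
(V^{(j)})^2\ge P^{j-1}V^2,\qquad H^{(j)}=(4P)^jH\le N^9.
\]
Thus $(V^{(j)})^2/H^{(j)}\ge4^{-J}P^{49}\ge P^{20}$, and the hypotheses hold at each step. At the end we have $(V^{(J)})^2\ge P^J\ge N^7$. But the last peak is bounded by $N^3$, so it never reaches the value $V^{(J)}$. This contradicts \eqref{p2}.\qed

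\section{Cusp forms}\label{sec5}

\subsection{Mass in the cusps}
\begin{lemma}\label{escape}
If $f$ is a cuspidal newform of level $N$ and $H\ge1$, then
\[
\int_{\{\hgt>H\}}|f|^2\,dm\ll N^\eps H^{-1}.
\]
\end{lemma}
\begin{proof}
For $d\mid N$ we have $|f(W_dz)|=|f_d(z)|$, where $f_d$ is another cuspidal newform of level $N$, with the same weight and eigenvalue \cite{AL}. By \eqref{zones}, it suffices to treat the strip $y>H/N$.

Write
\[
f(z)=\sum_{n\ne0}b_f(n)|n|^{-1/2}W_{\pm}(|n|y)e(nx),
\]
where $\pm$ is the sign of $n$. The Whittaker functions satisfy $W_\pm(y)\ll y^{1/4}e^{-y}$. By Hoffstein and Lockhart \cite{HL}, together with Siegel's theorem in the dihedral case, $b_f(n)\ll N^\eps|\lambda_f(|n|)|$ (see \cite[\S2]{HM}). Now \eqref{Iw} gives $\int_0^1|f(x+iy)|^2dx\ll N^\eps$ for $y\ge1/N$. Integrate against $y^{-2}dy$ over $y>H/N$, and divide by the volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
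Take $H=N^{\eta/2}$. Apply Theorem \ref{main} to $S\cap Y(H)$, with $\eta/2$ in place of $\eta$. The rest of $S$ is covered by Lemma \ref{escape}.
\end{proof}

\subsection{Averages over balls}
The operator $\cM_R$ is self-adjoint, preserves integrals, and is a contraction on $L^1$. The spherical function with parameter $t$ is $O((1+r)e^{(|\Im t|-1/2)r})$ at radius $r$, and Selberg's bound gives $|\Im t|\le1/4$ on the nonconstant spectrum. So for $R\ge1$,
\begin{equation}\label{mix}
\Big\|\cM_Rg-\int g\,dm\Big\|_2\ll
\begin{cases}
e^{-R/5}\|g\|_2&\text{for all }g\in L^2(Y_0(N)),\\
Re^{-R/2}\|g\|_2&\text{if $g$ is orthogonal to the cusp forms.}
\end{cases}
\end{equation}

\begin{proof}[Proof of Theorem \ref{balls}]
Put $\eta=\delta/5$. Write $|f|^2=\rho_1+\rho_2$, where $\rho_2$ is the restriction of $|f|^2$ to the set where $|f|^2>N^\eta$. This set has measure at most $N^{-\eta}$, so $\|\rho_2\|_1\ll N^{-c}$ by Theorem \ref{cusp}. Also $\|\rho_1\|_2\le N^{\eta/2}$. Hence \eqref{mix} gives
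\[
\big\|\cM_R|f|^2-1\big\|_1\ll N^{-c}+N^{\delta/10}e^{-R/5}\le N^{-c}+N^{-\delta/10}.
\]
The theorem follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{size}]
By Theorem \ref{cusp}, the set where $\frac12\le|f|\le N^{\eps/2}$ carries mass at least $\frac34-o(1)$. Its measure is therefore $\gg N^{-\eps}$, which proves the first two claims.

Now let $f$ be holomorphic of weight $\kappa$. Then $\log|f|-\frac\kappa2\log y$ is subharmonic, so that
\[
\log|f|\le\cM_R\log|f|+\kappa R/2.
\]
Take $R=10\eps\log N$, and let $U$ be the set where $|f|\ge\frac12$ and $\cM_R|f|^2\le N^{2\eps}$. Then $m(U)\gg N^{-\eps}$. On $U$, Jensen's inequality gives $\cM_R\log^+|f|\le\frac12\log(1+N^{2\eps})$. Hence on $U$, for large $N$,
\[
\cM_R\log^-|f|\le C_3\,\eps\log N,
\]
where $C_3$ depends only on $\Lambda$.

Let $\psi=\cM_R\one_U/m(U)$. By self-adjointness, $\int\psi\log^-|f|\,dm\le C_3\eps\log N$. By \eqref{mix} we have $\|\psi-1\|_2\ll N^{-\eps}$, so $\psi\ge\frac12$ outside a set of measure $o(1)$. It follows that
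\[
m\{|f|<N^{-\sqrt\eps}\}\le2C_3\sqrt\eps+o(1).
\]
As $\eps$ is arbitrary, the lower bound for $|f|$ follows. The upper bound is Chebyshev's inequality.
\end{proof}

\section{Main term estimation for Eisenstein series}\label{sec6}

In this section $N$, $\chi$ and $E$ are as in Theorem \ref{eis}, and $s=\frac12+iT$.

\subsection{Preparation}
We recall some facts from \cite[\S\S3, 8]{PY}. The function $E$ is a multiple of a newform Eisenstein series, so it is an eigenform. Its constant term at $\infty$ is $y^s$. Its constant term at $0$ is $\varphi(s)y^{1-s}$, where $|\varphi(s)|=1$ and
\begin{equation}\label{phi}
-\frac{\varphi'}\varphi(s)=3\log N+4\Re\frac{L'}L(1+2iT,\overline\chi)+O(1).
\end{equation}
The functional equation gives $|E(W_Nz)|=|E(z)|$. The nonconstant Fourier terms at $\infty$ have the form $b_E(n)\sqrt y\,K_{iT}(2\pi|n|y)e(nx)$, with $b_E(n)\ll N^{-1/2+\eps}|n|^\eps$. Hence
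\begin{equation}\label{nonconst}
\int_0^1|E(x+iy)-y^s|^2\,dx\ll N^{-1+\eps}\qquad(y\ge1/N).
\end{equation}

For an interval $\mathcal J\subset(1,\infty)$, let $e^\infty_{\mathcal J}$ be the function on $Y_0(N)$ which equals $y$ on the strip $Ny\in\mathcal J$ and vanishes elsewhere. Put
\[
e_{\mathcal J}=e^\infty_{\mathcal J}+e^\infty_{\mathcal J}\circ W_N.
\]
This is a sum of incomplete Eisenstein series, so it is orthogonal to the cusp forms. For $\mathcal J=(H_1,H_2]$ we have
\begin{equation}\label{eJ}
\int e_{\mathcal J}\,d\mu=2\log\frac{H_2}{H_1},\qquad\int e_{\mathcal J}^2\,d\mu\le\frac{4H_2}N.
\end{equation}

\begin{lemma}\label{bulk}
For $H\ge N^{\delta/30}$ we have
\begin{gather}
\int\big||E|^2\one_{\{\hgt>H\}}-e_{(H,\infty)}\big|\,d\mu\ll N^\eps H^{-1/2},\label{tail}\\
\int_{Y(H)}|E|^2\,d\mu=\log N+2\log H+4\Re\frac{L'}L(1+2iT,\overline\chi)+O(1).\label{mass}
\end{gather}
\end{lemma}
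\begin{proof}
By \eqref{zones}, the set $\{\hgt>H\}$ is the union of the strip $S_\infty=\{y>H/N\}$ and $S_0=W_NS_\infty$. From \eqref{nonconst} and the Cauchy--Schwarz inequality,
\[
\int_{S_\infty}\big||E|^2-y\big|\,d\mu\ll N^\eps H^{-1/2},
\]
and the same holds on $S_0$ by symmetry.

It remains to bound the integral of $y$ over the part of $S_\infty$ which lies in $S_0$. By \eqref{AL}, a point $x+iy$ of this part satisfies $|c_1x+c_2|<(y/H)^{1/2}$ for some integers $c_1,c_2$ with $1\le c_1<(Hy)^{-1/2}$. So $y<1$, and for each $y$ the admissible $x\in[0,1)$ have measure at most $2/H$. The integral is therefore $O(H^{-1}\log N)$. This proves \eqref{tail}.

The Maass--Selberg relation \cite[Chapter 6]{I2} gives, as $Z\to\infty$ with $N$ fixed,
\[
\int_{Y(NZ)}|E|^2\,d\mu=2\log Z-\frac{\varphi'}\varphi(s)+o(1).
\]
There is no oscillating term, because the constant term at $\infty$ does not involve $y^{1-s}$. For large $Z$, the integral of $e_{(H,\infty)}$ over $Y(NZ)$ is $2\log(NZ/H)$. Subtracting, and using \eqref{tail} and \eqref{phi}, we obtain \eqref{mass}.
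\end{proof}

\subsection{Proof of Theorem \ref{eis}}
Put $\mathcal V=\Vol(Y_0(N))\asymp N$, $\rho=\mathcal V|E|^2$, and $H=N^{\delta/30}$. The classical zero-free region and Siegel's theorem give $\frac{L'}L(1+2iT,\overline\chi)\ll N^\eps$. So \eqref{mass} shows that $\int_{Y(N^2)}\rho\,dm\ll N^\eps$.

The set $S=Y(H)\cap\{\rho>H^3\}$ thus has $m(S)\le H^{-2}$. Theorem \ref{main}, with $\eta=\delta/30$, gives $\int_S\rho\,dm\ll N^{-c}$. Let $\rho_1$ be the restriction of $\rho$ to $Y(H)\setminus S$, and put
\[
H_1=e^R(\log N)^{-4},\qquad H_2=e^R\log N.
\]
By \eqref{tail},
\[
\rho=\rho_1+\mathcal Ve_{(H,H_1]}+\mathcal Ve_{(H_1,H_2]}+\mathcal Ve_{(H_2,\infty)}+\rho_2,\qquad\|\rho_2\|_1\ll N^{-c}.
\]
We apply $\cM_R$ to each term.
\begin{itemize}
\item We have $0\le\rho_1\le H^3$ and $H^3e^{-R/5}\le N^{-\delta/10}$. By \eqref{mix}, outside a set of measure $O(N^{-c})$ the function $\cM_R\rho_1$ equals the right side of \eqref{mass}.
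\item By \eqref{eJ} and the second case of \eqref{mix}, the average of the second term differs from $2\log(H_1/H)$ by $O(Re^{-R/2}H_1^{1/2})=O(1/\log N)$ in $L^2$. The difference is therefore at most $1$ outside a set of measure $O((\log N)^{-2})$.
\item The third term is nonnegative and has mean $10\log\log N$. Its average is at most $(\log\log N)^2$ outside a set of measure $O(1/\log\log N)$.
\item The average of the fourth term vanishes at $z$ unless $\hgt(z)>e^{-R}H_2=\log N$. By \eqref{zones}, such $z$ have measure $O(1/\log N)$.
\item We have $|\cM_R\rho_2|\le1$ outside a set of measure $O(N^{-c})$.
\end{itemize}
Adding these five contributions gives \eqref{eismain}.

Finally, the left side of \eqref{mass} is nonnegative. So the main term of \eqref{eismain} is at least $2R-2\log H-O(1)\ge R$.\qed

\section{Supersingular elliptic curves}\label{sec7}

We now prove Theorem \ref{super}. Let $D$ be the quaternion algebra ramified at $N$ and $\infty$, let $G=D^\times/\mathbb G_m$, and let $X=G(\mathbb Q)\backslash G(\mathbb A)$. By Deuring's correspondence, the supersingular $j$-invariants form the quotient of $X$ by $G(\mathbb R)$ and the unit group of a completed maximal order, compatibly with the Hecke operators (see \cite{Gr}). The measure $m$ gives each point mass $\asymp1/N$.

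We repeat Sections \ref{sec2}--\ref{sec4} with this finite set in place of $Y_0(N)$. An Eichler order of level $\ell\ell'$ takes the place of $\Gamma_0(N\ell\ell')$, and $v_d$ now denotes the right translate of $v$ by $\prod_{\ell\mid d}t_\ell$. The following changes are needed.
\begin{itemize}
\item We take $\cK$ to be the identity, $h=1$, and $\hgt=1$. Lemma \ref{sub} follows from the Hecke relations as before.
\item The trivial bound $\|g\|_\infty\ll N\|g\|_1$, for functions of level $N$, replaces \eqref{kernel}. Applied to $|v|^2$, it also replaces \eqref{sup} at the one place where that bound was used.
\item There is no continuous spectrum. The reduced norm maps the units of each completed Eichler order onto $\widehat{\mathbb Z}^\times$, so the only one-dimensional representation which occurs is the trivial one. In Lemma \ref{thin}, the function $g_0$ is therefore constant, and $\|g_0\|_2^2\le P^{-10}\|g\|_2^2$.
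\item The rest of the spectrum is spanned by the translates $v_d$ of newforms $v$ on $D$. By the Jacquet--Langlands correspondence, these match distinct holomorphic newforms of weight two, trivial character and squarefree level. The bounds \eqref{KS} and \eqref{Iw} follow from the Ramanujan bound for such forms, and the proof of Lemma \ref{few} is unchanged.
\end{itemize}
Section \ref{sec4} uses nothing else about $X$, so Theorem \ref{main} holds for $\phi$ with $H=1$. A set of at most $N^{1-\eta}$ points has measure at most $N^{-\eta/2}$ for large $N$, and the first assertion of Theorem \ref{super} follows. The second follows by taking $S$ to be the support of $\phi$.\qed

\end{document}
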